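\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Mean Field Quantum $p$-Spin Glasses]
{Ground State Energy and Optimal State Preparation for Mean Field Quantum $p$-Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
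We show that the largest eigenvalue of the Gaussian $p$-local Pauli Hamiltonian
on $n$ qubits, normalized to unit variance, is $(1+o(1))\sqrt{3n}/p$ when $p$ is
large and $p^2/n$ is small. This closes a gap of order $p$ between the known
bounds. We also give an efficient quantum algorithm which attains a fraction
$1-o(1)$ of this energy, and does the same for the Sachdev-Ye-Kitaev model. The
proofs rest on Gaussian integration by parts for non-commuting interactions.
\end{abstract}

\maketitle

\section{Introduction}

The ground state of the classical $p$-spin glass is by now well understood. Its
energy is determined by the Parisi formula \cite{Guerra,Talagrand}, and for even
$p\ge4$ broad classes of algorithms are known to stop short of it \cite{GJ,HS}.
Much less is known about the quantum $p$-spin glass, in which every product of
$p$ Pauli operators receives an independent coupling. Erd\H os and Schr\"oder
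\cite{ES} found its limiting density of states. Anschuetz, Gamarnik and Kiani
\cite{AGK} took up the ground state energy, and computed the best energy of a
product state for large $p$. A Parisi formula for the product state energy is
given in \cite{Bh}, and lower bounds on the complexity of states that do better
are given in \cite{AG,AGK2}. For the ground state energy itself, even the order
of growth in $p$ has remained open. With the Hamiltonian normalized to unit
variance, the matrix Khintchine inequality gives an upper bound of order
$\sqrt n$. Basso, Chen and Dalzell \cite{BCD} obtained a lower bound of order
$\sqrt n/p$ by analyzing a dissipative quantum algorithm. To our knowledge these
are the best bounds available for large $p$.

We settle two questions. First, we prove that the ground state energy is
asymptotically $\sqrt{3n}/p$. This holds if $n\to\infty$ first and $p\to\infty$
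afterwards, and also along any sequence with $1\ll p\ll\sqrt n$. Second, we show
that in the same regime there is no gap between the ground state energy and the
energy that a quantum computer can reach efficiently. The algorithm has two
steps: evolve one half of $n$ Bell pairs with the Hamiltonian, then apply one
fixed two-qubit gate to each pair.

Our derivative bounds and our proof of universality draw on Crawford \cite{Cr}. He showed that Gaussian integration by
parts remains effective for quantum spin glasses if the exponential of the
Hamiltonian is differentiated in the couplings through the Lie-Trotter formula
\begin{equation}\label{trotter}
e^{X+Y}=\lim_{k\to\infty}\big(e^{X/k}e^{Y/k}\big)^k .
\end{equation}
In this way he proved universality of the free energy, and its convergence for
the transverse field Sherrington-Kirkpatrick model. We apply integration by parts
to high powers of the Hamiltonian and to its evolution in real time. It splits
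the Hamiltonian into a part $A$ which differentiates in the couplings and the
adjoint $A^*$. Our upper bound is an estimate for the norm of $A$. Our algorithm
works because $e^{-\ii tH}$, as a function of the couplings, is almost an
eigenvector of $A$.

The Hamiltonians are as follows. Let $\sigma_i^x,\sigma_i^y,\sigma_i^z$ be the
Pauli operators on the $i$th factor of $(\mathbb C^2)^{\otimes n}$. The quantum
$p$-spin glass is
\begin{equation}\label{spin}
H=\Big[3^p\binom np\Big]^{-1/2}\sum_{i_1<\dots<i_p}\ \sum_{\alpha\in\{x,y,z\}^p}
g_{i_1\dots i_p}^{\alpha}\,\sigma_{i_1}^{\alpha_1}\cdots\sigma_{i_p}^{\alpha_p},
\end{equation}
with independent standard Gaussian couplings. For even $n$ and $p$, let
$c_1,\dots,c_n$ be self-adjoint operators on $\mathbb C^{2^{n/2}}$ with
$c_ic_j+c_jc_i=2\delta_{ij}$. The Sachdev-Ye-Kitaev (SYK) model is
\begin{equation}\label{syk}
H=\binom np^{-1/2}\,\ii^{p(p-1)/2}\sum_{i_1<\dots<i_p}g_{i_1\dots i_p}\,c_{i_1}\cdots c_{i_p}.
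\end{equation}
Since $H$ and $-H$ have the same law, we follow \cite{AGK} and refer to the
largest eigenvalue as the ground state energy.

More is known about the SYK model, and the closest precursor of our upper bound
concerns it. Basu, Kothari and Midha \cite{BKM} proved that its norm is
$(1+o(1))\sqrt{2n}/p$ for $1\ll p\ll\sqrt n$. They represent the moments of $H$ by
twisted creation and annihilation operators, and compare these with a deformed
oscillator through the spectrum of the matrix of commutation signs. We use the
same representation. For fermions, the leading correction to the oscillator
relation has a favorable sign. For spins it does not, and bounding it by its norm
controls only moments of order $o(n/p)$, whereas moments of order larger than $n$
are needed. The new ingredient here is a recursion in the degree of the
interaction, Lemma \ref{recursion}, which controls this correction. For fixed
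$p$, the SYK free energy and spectral edge are treated in \cite{He}.

On the algorithmic side, Hastings and O'Donnell \cite{HO} obtained a constant
fraction of the SYK ground state energy for $p=4$ by rotating a simple state of
an enlarged system. The algorithm of \cite{BCD} obtains a constant fraction for
large $p$, by \cite{BKM}. We know of no earlier proof, for either model, that an
efficient algorithm has approximation ratio tending to one. Several of the ideas
behind ours come from physics. The deformed oscillator \cite{BS} describes the
moments of these models \cite{ES,BNS}, and the edge of its spectrum is the
predicted ground state energy, see \cite{GV} for the SYK model. The likeness of
\eqref{spin} and \eqref{syk} for large $p$ was stressed in \cite{SW}. The
hyperbolic functions which govern our dynamics appear in the theory of operator
growth \cite{RSS}. The coupling between two copies that we use is the one studied
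in \cite{MQ}, and its use to undo a phase proportional to operator size appears
in \cite{Brown}.

Section \ref{Results} fixes notation and states the theorems. Section
\ref{Upper} develops the integration by parts and proves the upper bound. Section
\ref{Prep} analyzes the algorithm, which also supplies the lower bound. Section
\ref{Univ} treats fluctuations and couplings which are not Gaussian.

\section{Results}\label{Results}

We treat both models together. A \emph{letter} at the site $i\in\{1,\dots,n\}$ is
one of $\sigma_i^x,\sigma_i^y,\sigma_i^z$ in the spin model, and is $c_i$ in the
SYK model. Thus there are $d=3$ or $d=1$ letters per site. A \emph{word} $a$ is a
set of letters at distinct sites. We write $|a|$ for its length and $\supp a$ for
its set of sites. Let $P_a$ be the product of its letters in increasing order of
sites, multiplied by $\ii^{|a|(|a|-1)/2}$ in the SYK model. Each $P_a$ is
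self-adjoint and unitary. Let $\W_s$ be the set of words of length $s$, let
$M_s=|\W_s|=d^s\binom ns$, and put $M=M_p$.

Let $D\le2^n$ be the dimension of the Hilbert space and let $\tr=D^{-1}\Tr$. The
operators $P_a$, with $a$ of any length, form an orthonormal basis of the space
$\mathbb M_D$ of $D\times D$ matrices with inner product $\tr(X^*Y)$. For real
couplings $\xi=(\xi_a)_{a\in\W_p}$ we set
\[
H(\xi)=M^{-1/2}\sum_{a\in\W_p}\xi_aP_a,\qquad \lambda(\xi)=\lambda_{\max}(H(\xi)).
\]
We write $g$ for independent standard Gaussian couplings, so that $H(g)$ is
\eqref{spin} or \eqref{syk}. The parameters of the problem are
\[
\kappa=\begin{cases}4/3&\text{for spins},\\ 2&\text{for SYK},\end{cases}
\qquad \gamma=\frac{\kappa p^2}{n},\qquad \eta=\frac1p+\gamma .
\]
Throughout the paper we assume $\eta\le\eta_0$, where $\eta_0\le e^{-8}$ is a
sufficiently small absolute constant. The symbol $C$ denotes absolute constants,
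which may change from line to line.

\begin{theorem}\label{energy}
For both models,
\[
1-C\eta^{1/5}\ \le\ \frac{\sqrt\gamma}{2}\,\E\lambda(g)\ \le\ 1+C\eta\log\frac1\eta .
\]
Moreover $\mathbb P(|\lambda(g)-\E\lambda(g)|\ge u)\le2e^{-u^2/2}$ for all $u>0$.
In particular, if $p\to\infty$ and $p^2/n\to0$, the ground state energy of the
quantum $p$-spin glass \eqref{spin} satisfies
\[
\frac{p}{\sqrt n}\,\lambda(g)\longrightarrow\sqrt3\qquad\text{in probability}.
\]
\end{theorem}

\begin{remark}
If $p$ is fixed and $n\to\infty$ then $\eta\to1/p$, so the theorem covers the
iterated limit as well. The Hamiltonian of \cite{AGK} is $3^{p/2}H$. In that
normalization every limit point of $\E\lambda/\sqrt n$ is
\[
\big(1+O(p^{-1/5})\big)\,\frac{3^{(p+1)/2}}{p},
\]
while product states reach $(1+o(1))\sqrt{2\log p}$. For the SYK model the
theorem returns the value $\sqrt{2n}/p$ of \cite{BKM}. We do not determine the
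energy at a fixed $p$, and we do not treat $p$ of order $\sqrt n$ or larger.
\end{remark}

Next we describe the algorithm. Define the \emph{size operator} $S$ on
$\mathbb M_D$ by $S(P_a)=|a|P_a$. Given $\tau\ge1$, put
\begin{equation}\label{state}
T=\frac{\tau}{\sqrt\gamma},\qquad \theta=\frac{\pi}{2p},\qquad
\Psi_\tau(\xi)=e^{\ii\theta S}\big(e^{-\ii TH(\xi)}\big).
\end{equation}
This is a unit vector of $\mathbb M_D$, so $\varrho_\tau=D^{-1}\Psi_\tau\Psi_\tau^*$
is a density matrix. Its energy is
\[
e_\tau(\xi)=\Tr\big(H(\xi)\varrho_\tau(\xi)\big)\le\lambda(\xi).
\]

\begin{theorem}\label{algorithm}
For both models and every $\tau\ge1$,
\[
\Big|\frac{\sqrt\gamma}{2}\,\E e_\tau(g)-\tanh\tau\Big|\le C\tau^4e^{2\tau}\sqrt\eta .
\]
For $\tau=\frac18\log\frac1\eta$ we have
$\E[\lambda(g)-e_\tau(g)]\le C\eta^{1/5}\,\E\lambda(g)$. In particular, with this
choice, $e_\tau(g)/\lambda(g)\to1$ in probability if $p\to\infty$ and $p^2/n\to0$.
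\end{theorem}

\begin{remark}
The state $\varrho_\tau$ is easy to prepare. Let $\Phi\in\mathbb C^D\otimes\mathbb C^D$
be a product of Bell pairs. The map $X\mapsto(X\otimes1)\Phi$ is an isometry from
$\mathbb M_D$ onto $\mathbb C^D\otimes\mathbb C^D$, and $\varrho_\tau$ is the first
marginal of the image of $\Psi_\tau$. So one starts from $\Phi$, applies
$e^{-\ii TH}\otimes1$, applies $e^{\ii\theta S}$, and discards the second copy. Here
$S=\sum_iS_i$, where the commuting operators $S_i$ project onto the words which
occupy the site $i$. For spins, $1-S_i$ projects onto the $i$th Bell pair, so
$e^{\ii\theta S}$ is a single layer of two-qubit gates. For the SYK model,
$1-2S_i$ is conjugation by $\prod_{j\ne i}c_j$, which is a Pauli string on the two
copies in the Jordan-Wigner representation. The evolution can be implemented by
\eqref{trotter}, see \cite{Lloyd}. With high probability the number of gates is
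polynomial in $n$, the number of terms of $H$ and the inverse accuracy. For each
$\varepsilon>0$ and each fixed $p\ge p(\varepsilon)$, this is a polynomial time
quantum algorithm whose expected energy is at least $(1-\varepsilon)\E\lambda$ for
large $n$.
\end{remark}

Finally, neither result depends on the couplings being Gaussian.

\begin{theorem}\label{universal}
Let the $\xi_a$ be i.i.d.\ with mean $0$, variance $1$ and finite third moment,
and put $m=M/(\E|\xi_a|^3)^2$. Then for $\tau\ge1$,
\[
|\E\lambda(\xi)-\E\lambda(g)|\le Cn^{2/3}m^{-1/6},\qquad
|\E e_\tau(\xi)-\E e_\tau(g)|\le CT^3\sqrt{n/m}.
\]
If $m\ge n^4$ and $\tau=\frac18\log\frac1\eta$, then both $\E\lambda(\xi)$ and
$\E e_\tau(\xi)$ equal $2\gamma^{-1/2}(1+O(\eta^{1/5}))$.
\end{theorem}

\begin{remark}
Suppose $\xi_a=\pm\delta^{-1/2}$ with probability $\delta/2$ each, and $\xi_a=0$
otherwise. Then $m=\delta M$ is the expected number of terms in the Hamiltonian.
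Taking $m=n^4$ gives instances on which the algorithm is asymptotically optimal
and runs in time polynomial in $n$, throughout the range $1\ll p\ll\sqrt n$.
\end{remark}

\section{Integration by Parts and the Upper Bound}\label{Upper}

The proof compares interactions of different degrees, and it requires several
independent copies of each. Fix $0\le s\le p$ and a finite set $U$ of
\emph{labels}. Let $(g_{a,u})_{a\in\W_s,u\in U}$ be independent standard Gaussians.
We work in the Hilbert space of $\mathbb M_D$-valued functions of these variables,
with inner product
\[
\ip\varphi\psi=\E\tr(\varphi^*\psi).
\]
Matrices act on this space by left multiplication. All functions that we consider
are smooth with polynomially bounded derivatives. Write $\partial_{a,u}$ for the
derivative in $g_{a,u}$. Gaussian integration by parts states that
\begin{equation}\label{ibp}
g_{a,u}=\partial_{a,u}+\partial_{a,u}^*,\qquad\text{and hence}\qquad
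[\partial_{a,u},\partial_{b,v}^*]=\delta_{ab}\delta_{uv}.
\end{equation}
The number operator $\N=\sum_{a,u}\partial_{a,u}^*\partial_{a,u}$ has eigenvalue $L$
on the span of the Hermite polynomials of degree $L$. Define
\[
A_u=M_s^{-1/2}\sum_{a\in\W_s}P_a\partial_{a,u}.
\]
Let $\Lambda_s(L)$ be the smallest constant such that
\[
\sum_{u\in U}\|A_u\psi\|^2\le\Lambda_s(L)\|\psi\|^2
\]
for every finite set $U$ and every polynomial $\psi$ of degree at most $L$. It is
nondecreasing in $L$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{trivial}
\sum_u\|A_u\psi\|^2\le\ip\psi{\N\psi},\qquad\text{so}\qquad\Lambda_s(L)\le L .
\end{equation}
When $s=p$ and there is a single label we omit it. In that case \eqref{ibp} gives
\[
H(g)=A+A^*.
\]

The bound \eqref{trivial} would be sharp if the $P_a$ commuted. To improve it we
need to know how often they do not. For two letters $\alpha,\beta$ at one site, let
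$\chi(\alpha,\beta)=\one_{\alpha\ne\beta}$ in the spin model and
$\chi(\alpha,\beta)=1$ in the SYK model. For $a,b\in\W_s$ we then have
\[
P_aP_b=\pm\,\epsilon(a,b)P_bP_a,\qquad
\epsilon(a,b)=\prod_{i\in\supp a\cap\supp b}\big(1-2\chi(a_i,b_i)\big),
\]
where $a_i$ is the letter of $a$ at $i$. The sign $\pm$ does not depend on $a,b$.
It is $+$ except in the SYK model with $s$ odd.

We give $\W_s$ the uniform probability measure. For functions $f,f'$ from $\W_s$ to
a Hilbert space, norms and inner products are taken in $L^2$ of this measure, and
$\bar f$ denotes the mean of $f$. Set
\[
K_s(f',f)=M_s^{-2}\sum_{a,b\in\W_s}\epsilon(a,b)\ip{f'(b)}{f(a)} .
\]
For $0\le j\le s$ and $z\in\W_j$, let $(\D_jf)(z)$ be the average of $f(a)$ over all
$a\in\W_s$ which contain $z$. This is a conditional expectation, so $\D_j$ is a
contraction from $L^2(\W_s)$ to $L^2(\W_j)$ which preserves the mean.

\begin{lemma}\label{kernel}
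Let $\gamma_s=\kappa s^2/n$ and $w_j=\kappa^j\binom sj^2/\binom nj$. Then $w_0=1$,
$w_1=\gamma_s$ and $w_j\le\gamma_s^j/j!$. There are symmetric stochastic matrices
$Q_j$ on $\W_j$ such that
\begin{equation}\label{expansion}
K_s(f',f)=\sum_{j=0}^s(-1)^jw_j\ip{\D_jf'}{Q_j\D_jf}.
\end{equation}
Moreover, $\|\D_1f-\bar f\|^2\le\|f\|^2/s$ for $s\ge1$.
\end{lemma}

\begin{proof}
The bound on $w_j$ follows from $\binom sj\le s^j/j!$ and
$\binom sj/\binom nj\le(s/n)^j$. For $z,z'\in\W_j$ let
$\chi(z,z')=\prod_i\chi(z_i,z_i')$ if the two supports agree, and $\chi(z,z')=0$
otherwise. Expanding the product which defines $\epsilon$,
\[
\epsilon(a,b)=\sum_{j=0}^s(-2)^j\sum_{z,z'\in\W_j}\chi(z,z')\one_{z\subset a}\one_{z'\subset b}.
\]
The symmetric matrix $\chi$ on $\W_j$ has row sums $r^j$, where $r=2$ for spins and
$r=1$ for SYK. In both cases $\kappa=2r/d$. Put $Q_j=r^{-j}\chi$. A uniform word of
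$\W_s$ contains a given $z\in\W_j$ with probability $\binom sj/M_j$. So the $j$th
term of $K_s(f',f)$ is
\[
(-2r)^j\binom sj^2M_j^{-2}\cdot M_j\ip{\D_jf'}{Q_j\D_jf},
\]
which gives \eqref{expansion}.

It suffices to prove the last claim for scalar functions. By duality we must show
that $\|\D_1^*h\|^2\le\|h\|^2/s$ for every $h$ on $\W_1$ with mean zero. Here
$(\D_1^*h)(a)$ is the average of $h$ over the $s$ letters of $a$. Let $h_i$ be the
average of $h$ over the letters at the site $i$, so that $\sum_ih_i=0$. Then
\[
\|\D_1^*h\|^2=\frac{\|h\|^2}{s}+\frac{s-1}{s}\,
\frac{\sum_{i\ne i'}\overline{h_i}\,h_{i'}}{n(n-1)},
\]
and the last sum equals $-\sum_i|h_i|^2\le0$.
\end{proof}

The form $K_s$ enters through the following identity. Given functions
$(\varphi_u)_{u\in U}$, define
\begin{equation}\label{fuv}
f_{uv}(a)=M_s^{1/2}P_a\partial_{a,u}\varphi_v,\qquad\text{so that}\qquad
\bar f_{uv}=A_u\varphi_v .
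\end{equation}
By \eqref{ibp} and the relation $P_a^2=1$,
\[
A_uA_v^*=\delta_{uv}\pm M_s^{-1}\sum_{a,b}\epsilon(a,b)(P_b\partial_{b,v})^*(P_a\partial_{a,u}).
\]
Therefore
\begin{equation}\label{exchange}
\Big\|\sum_uA_u^*\varphi_u\Big\|^2=\sum_u\|\varphi_u\|^2\pm\sum_{u,v}K_s(f_{vu},f_{uv}).
\end{equation}

We now come to the main step. The quantity $\D_jf_{uv}(z)$ involves the words which
contain $z$. If we regard $z$ as part of the label, what remains of these words is
an interaction of degree $s-j$. So the terms of \eqref{expansion} can be bounded by
constants $\Lambda$ of lower degree.

\begin{lemma}\label{recursion}
Let $1\le s\le p$, let $w_j$ be as in Lemma \ref{kernel}, and let $\rho=n/(n-p)$.
Put $\omega=1-2\sum_{j\ \mathrm{odd}}w_j$. Then $0\le\omega\le1-2\gamma_s$, and for
every $L\ge0$,
\[
\Lambda_s(L+1)\le1+\omega\,\Lambda_s(L)+\sum_{j=1}^sw_j\rho^j\Lambda_{s-j}(L).
\]
\end{lemma}

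\begin{proof}
The bounds on $\omega$ follow from $\gamma_s\le\sum_{j\text{ odd}}w_j\le\sinh\gamma$.

The map $\psi\mapsto(A_u\psi)_u$ sends polynomials of degree at most $L+1$ to families
of polynomials of degree at most $L$. Its adjoint is
$(\varphi_u)_u\mapsto\sum_uA_u^*\varphi_u$, and the two maps have the same norm. It is
thus enough to bound \eqref{exchange} when each $\varphi_u$ has degree at most $L$.

Let $q=\sum_{j\ge0}(-1)^jw_j$, so that $q=\omega+\sum_{j\ge1}w_j\ge0$. Each $Q_j$ is a
self-adjoint contraction which fixes the constants. Separating the means in
\eqref{expansion}, we get
\[
K_s(f',f)=q\ip{\bar f'}{\bar f}+\sum_{j\ge1}(-1)^jw_j\ip{\D_jf'-\bar f'}{Q_j(\D_jf-\bar f)}.
\]
Hence $|K_s(f',f)|\le\frac12(G(f')+G(f))$, where
\[
G(f)=q\|\bar f\|^2+\sum_{j\ge1}w_j\big(\|\D_jf\|^2-\|\bar f\|^2\big)
=\omega\|\bar f\|^2+\sum_{j\ge1}w_j\|\D_jf\|^2 .
\]
So the last sum in \eqref{exchange} is at most $\sum_{u,v}G(f_{uv})$ in absolute value.
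By \eqref{fuv} we have $\sum_u\|\bar f_{uv}\|^2\le\Lambda_s(L)\|\varphi_v\|^2$. The lemma
will follow once we show that, for each $v$ and each $1\le j\le s$,
\begin{equation}\label{claim}
\sum_u\|\D_jf_{uv}\|^2\le\rho^j\Lambda_{s-j}(L)\|\varphi_v\|^2 .
\end{equation}

Fix $v$ and $j$, and write $\varphi=\varphi_v$. For $z\subset a$ with $|z|=j$ we have
$P_a=\zeta\,\varsigma(a,z)P_zP_{a\setminus z}$, where $\varsigma(a,z)=\pm1$ and the phase
$\zeta$ depends only on $s$ and $j$. For spins both are $1$. Introduce independent
standard Gaussians $h_{b,(z,u)}$, indexed by words $b\in\W_{s-j}$ and labels
$(z,u)\in\W_j\times U$. We realize the original variables as
\[
g_{a,u}=\binom sj^{-1/2}\sum_{z\subset a,\ |z|=j}\varsigma(a,z)\,h_{a\setminus z,(z,u)} .
\]
These are independent standard Gaussians, because no variable $h$ is used twice. As
a function of $h$, the polynomial $\varphi$ has the same norm and has degree at most
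$L$. It does not depend on $h_{b,(z,u)}$ when the supports of $b$ and $z$ meet. Let
$\tilde A_{(z,u)}$ be the operators of degree $s-j$ associated with the variables $h$.
By the chain rule,
\[
\zeta P_z\tilde A_{(z,u)}\varphi=M_{s-j}^{-1/2}\binom sj^{-1/2}\sum_{a\supset z}P_a\partial_{a,u}\varphi .
\]
Since $\zeta P_z$ is unitary, the definition of $\Lambda_{s-j}(L)$ yields
\[
\sum_{z,u}\Big\|\sum_{a\supset z}P_a\partial_{a,u}\varphi\Big\|^2
\le M_{s-j}\binom sj\Lambda_{s-j}(L)\|\varphi\|^2 .
\]
The number of $a\in\W_s$ which contain $z$ is
$M'=d^{s-j}\binom{n-j}{s-j}=M_s\binom sj/M_j$. Consequently
\[
\sum_u\|\D_jf_{uv}\|^2=\frac{M_s}{M_jM'^2}\sum_{z,u}\Big\|\sum_{a\supset z}P_a\partial_{a,u}\varphi\Big\|^2
\le\frac{M_{s-j}}{M'}\Lambda_{s-j}(L)\|\varphi\|^2 .
\]
Finally,
\[
\frac{M_{s-j}}{M'}=\prod_{l=0}^{j-1}\frac{n-l}{n-l-(s-j)}\le\rho^j .
\]
This proves \eqref{claim}.
\end{proof}

To leading order the recursion reads
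$2\Lambda_s\le\gamma_s^{-1}+\Lambda_{s-1}$. The influence of lower degrees therefore
decays geometrically, and we may start from \eqref{trivial} at a degree slightly
below $p$.

\begin{proposition}\label{Lambda}
We have $\Lambda_p(pn)\le\gamma^{-1}\big(1+C\eta\log\frac1\eta\big)$.
\end{proposition}

\begin{proof}
Let $s_0=p-\lceil10\log p\rceil$, which is at least $p/2$ if $\eta_0$ is small. Put
\[
B=\frac1{(1-4\gamma)\gamma_{s_0}},\qquad B_s=B+pn\,(2/3)^{s-s_0}.
\]
We show by induction on $L$ that $\Lambda_s(L)\le B_s$ for all $0\le s\le p$ and
$L\le pn$. If $L=0$ or $s\le s_0$, this follows from \eqref{trivial}.

Let $s_0<s\le p$. We have $\rho\le1+2\gamma$ and $\gamma_s\le\gamma\le1/100$. Also
$\sum_{j\ge1}w_jx^j\le e^{\gamma_sx}-1\le\gamma_sx+(\gamma_sx)^2$ for $0\le x\le2$. Using
this with $x=\rho$ and $x=3\rho/2$, together with $\omega\le1-2\gamma_s$, we find
\[
\omega+\sum_{j\ge1}w_j\rho^j\le1-(1-4\gamma)\gamma_s\le1-\frac1B,\qquad
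\omega+\sum_{j\ge1}w_j(3\rho/2)^j\le1 .
\]
Multiply the first inequality by $B$ and the second by $pn(2/3)^{s-s_0}$, and add. The
result is
\[
1+\omega B_s+\sum_{j\ge1}w_j\rho^jB_{s-j}\le B_s ,
\]
so Lemma \ref{recursion} completes the induction.

Since $(2/3)^{10\log p}\le p^{-4}$, we conclude that
\[
\gamma\Lambda_p(pn)\le\frac{(p/s_0)^2}{1-4\gamma}+\frac\kappa p
\le1+C\Big(\frac{\log p}{p}+\gamma\Big)\le1+C\eta\log\frac1\eta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{energy}]
Let $L=pn$. If $\varphi$ is a polynomial of degree less than $L$, then $\|A\varphi\|$ and
$\|A^*\varphi\|$ are both at most $\Lambda_p(L)^{1/2}\|\varphi\|$. Applying $H=A+A^*$ to the
constant function $1$ a total of $L$ times gives
\[
\E\tr H^{2L}=\|H^L1\|^2\le\big(4\Lambda_p(L)\big)^L .
\]
Hence
\[
\E\lambda(g)\le\big(D\,\E\tr H^{2L}\big)^{1/2L}\le2^{1/2p}\cdot2\Lambda_p(pn)^{1/2},
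\]
and Proposition \ref{Lambda} gives the bound.
\end{proof}

\section{Preparation of the State}\label{Prep}

In this section $s=p$, there is a single label, and $H=H(g)$. We fix $\tau\ge1$, recall
that $T=\tau/\sqrt\gamma\ge1$, and study
\[
\psi_t=e^{-\ii tH},\qquad0\le t\le T,
\]
as a unit vector in the Hilbert space of Section \ref{Upper}. We will show that
$A\psi_t$ is close to an imaginary multiple of $\psi_t$. The gate $e^{\ii\theta S}$ turns
this multiple into a positive one, and the energy is then twice its value.

The first lemma says that $A$ obeys the relation of a deformed oscillator, up to an
error which is small as long as $\N$ is of order $1/\gamma$.

\begin{lemma}\label{oscillator}
We have $[A,A^*]=1-\gamma A^*A+\R$, where $\|\R\psi\|\le\gamma\eta\|\N\psi\|$ for all $\psi$.
\end{lemma}

\begin{proof}
Let $f(a)=M^{1/2}P_a\partial_a\psi$. Then $\bar f=A\psi$ and $\|f\|^2=\ip\psi{\N\psi}$. The
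sign in \eqref{exchange} is $+$, so $\|A^*\psi\|^2=\|\psi\|^2+K_p(f,f)$. By Lemma
\ref{kernel},
\[
\big|K_p(f,f)-(1-\gamma)\|\bar f\|^2\big|
\le\gamma\|\D_1f-\bar f\|^2+\sum_{j\ge2}w_j\|f\|^2
\le\Big(\frac\gamma p+\gamma^2\Big)\|f\|^2 .
\]
Thus $|\ip\psi{\R\psi}|\le\gamma\eta\ip\psi{\N\psi}$. The operator $\R$ is symmetric and
preserves each eigenspace of $\N$. So its norm on the eigenspace with eigenvalue $L$
is at most $\gamma\eta L$.
\end{proof}

Next we bound the derivatives of $\psi_t$ in the couplings. This is a real time
counterpart of the derivative bounds in \cite{Cr}.

\begin{lemma}\label{moments}
For all $a_1,\dots,a_j\in\W_p$ and all values of the couplings,
\begin{equation}\label{derivative}
\|\partial_{a_1}\cdots\partial_{a_j}e^{-\ii tH}\|_{\mathrm{op}}\le(tM^{-1/2})^j .
\end{equation}
For $t\le T$ we have $\ip{\psi_t}{\N\psi_t}\le T^2$ and $\ip{\psi_t}{S\psi_t}\le pT^2$, and
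$\ip{\psi_t}{\N^j\psi_t}\le CT^{2j}$ for $j\le4$.
\end{lemma}

\begin{proof}
By the Lie-Trotter formula, $e^{-\ii tH}$ is the limit of
$\big(\prod_a\exp(-\ii tg_aP_a/(k\sqrt M))\big)^k$ as $k\to\infty$. The convergence is
locally uniform in complex $g$, so the derivatives converge as well. A derivative of
order $j$ of this product is a sum of $k^j$ terms. For real $g$, each of them is a
unitary matrix times $(t/(k\sqrt M))^j$. This proves \eqref{derivative}. It follows that
\[
\ip{\psi_t}{\N(\N-1)\cdots(\N-j+1)\psi_t}
=\sum_{a_1,\dots,a_j}\|\partial_{a_1}\cdots\partial_{a_j}\psi_t\|^2\le t^{2j},
\]
which gives the stated bounds on the moments of $\N$.

For a multi-index $k=(k_a)_{a\in\W_p}$, let $h_k=\prod_a(\partial_a^*)^{k_a}1$ be the
corresponding Hermite polynomial, and let $\phi_k=h_k\prod_aP_a^{k_a}$. The order of the
last product only affects its sign. The $\phi_k$ are orthogonal, and they are joint
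eigenvectors of $\N$ and $S$. The eigenvalue of $\N$ is $\sum_ak_a$, and that of $S$ is at
most $p\sum_ak_a$. Their span contains $1$ and is invariant under $A$ and $A^*$, so it
contains every power of $H$. The exponential series for $\psi_t$ converges in $L^2$,
since it is dominated by $e^{t\|H\|_{\mathrm{op}}}$. So $\psi_t$ lies in the closure of
this span, and $\ip{\psi_t}{S\psi_t}\le p\ip{\psi_t}{\N\psi_t}$.
\end{proof}

\begin{lemma}\label{eigenvector}
Let $y_t=\gamma^{-1/2}\tanh(\sqrt\gamma\,t)$. Then
\[
\|A\psi_T+\ii y_T\psi_T\|\le C\gamma^{-1/2}\tau^4e^{2\tau}\sqrt\eta .
\]
\end{lemma}

\begin{proof}
Put $\varphi_t=(A+\ii y_t)\psi_t$, so that $\varphi_0=0$. We omit the subscript $t$ and use a
dot for the time derivative. Since $[A,H]=[A,A^*]$, Lemma \ref{oscillator} gives
\[
\dot\varphi=-\ii H\varphi-\ii\big(\psi-\gamma A^*A\psi+\R\psi\big)+\ii\dot y\psi .
\]
Using $A\psi=\varphi-\ii y\psi$ twice, and $A^*=H-A$, we obtain
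\[
A^*A\psi=A^*\varphi-\ii y\,(H\psi-\varphi+\ii y\psi)
=A^*\varphi-\ii yH\psi+\ii y\varphi+y^2\psi .
\]
Because $\dot y=1-\gamma y^2$, the multiples of $\psi$ cancel, and
\begin{equation}\label{ode}
\dot\varphi=-\ii H\varphi+\ii\gamma A^*\varphi-\gamma y\varphi+\gamma yH\psi-\ii\R\psi .
\end{equation}
The first term does not change the norm of $\varphi$, and the third decreases it. Hence
\begin{equation}\label{growth}
\frac{d}{dt}\|\varphi\|^2\le2\|\varphi\|\big(\gamma\|A\varphi\|+\gamma y\|H\psi\|+\|\R\psi\|\big).
\end{equation}

We estimate the three terms in turn, beginning with the last two. As $\psi_t$ is a
unitary matrix, $\|H\psi\|^2=\E\tr H^2=1$. So
$\gamma y\|H\psi\|\le\sqrt\gamma\le\sqrt\eta$. By Lemmas \ref{oscillator} and \ref{moments},
$\|\R\psi\|\le C\gamma\eta T^2=C\eta\tau^2$.

For the first term, split $\varphi$ into its spectral components on $\{\N\le n\}$ and
$\{\N>n\}$. Proposition \ref{Lambda} gives $\Lambda_p(n)\le4/\gamma$, which we apply to the
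former. We apply \eqref{trivial} to the latter. This gives
\[
\|A\varphi\|\le2\gamma^{-1/2}\|\varphi\|+n^{-1}\|\N^{3/2}\varphi\| .
\]
The operator $A$ lowers $\N$ by one, and $y\le T$. So by \eqref{trivial} and Lemma
\ref{moments},
\[
\|\N^{3/2}\varphi\|\le\|\N^2\psi\|+y\|\N^{3/2}\psi\|\le CT^4 .
\]
Note that $\gamma T^4/n=\tau^4/(\kappa p^2)\le\tau^4\eta$. Inserting these bounds into
\eqref{growth},
\[
\frac{d}{dt}\|\varphi\|^2\le2\|\varphi\|\big(2\sqrt\gamma\,\|\varphi\|+C\tau^4\sqrt\eta\big)
\qquad\text{for }0\le t\le T .
\]
Since $2\sqrt\gamma\,T=2\tau$, the lemma follows from Gronwall's inequality.
\end{proof}

It remains to analyze the gate. Multiplication by $P_a$ changes the length of a word by
$p$, unless the two overlap. So conjugation by $e^{\ii\theta S}$ should multiply $A$ by
$e^{\ii\theta p}=\ii$.

\begin{lemma}\label{rotation}
Let $\Psi=e^{\ii\theta S}\psi_T$. Then
\[
\big|\ip\Psi{A\Psi}-\ii\ip{\psi_T}{A\psi_T}\big|\le C\gamma^{-1/2}\tau^2\sqrt\eta .
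\]
\end{lemma}

\begin{proof}
For words $a$ and $b$, let $a\cdot b$ be the word such that $P_aP_b$ is a multiple of
$P_{a\cdot b}$. Then $a\cdot(a\cdot b)=b$. Checking on the basis of words, we find that as
operators on $\mathbb M_D$,
\[
e^{-\ii\theta S}P_ae^{\ii\theta S}=Z_aP_a,\qquad\text{where}\qquad
Z_a(P_b)=e^{\ii\theta(|a\cdot b|-|b|)}P_b .
\]
For $a\in\W_p$ let $\ell(a,b)=|\supp a\cap\supp b|$. Then
$p-2\ell(a,b)\le|a\cdot b|-|b|\le p$. So the eigenvalue of $Z_a-\ii$ on $P_b$ has modulus at
most $\min(2,2\theta\ell(a,b))$, and its squared modulus is at most $4\theta\ell(a,b)$. The
average of $\ell(a,b)$ over $a\in\W_p$ is $p|b|/n$. Therefore, by Lemma \ref{moments},
\[
\frac1M\sum_a\|(Z_a-\ii)^*\psi_T\|^2\le\frac{4\theta p}{n}\ip{\psi_T}{S\psi_T}\le\frac{2\pi pT^2}{n}.
\]
The operator $S$ commutes with each $\partial_a$. So the difference in the lemma equals
\[
M^{-1/2}\sum_a\ip{(Z_a-\ii)^*\psi_T}{P_a\partial_a\psi_T}.
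\]
By the Cauchy-Schwarz inequality and the bound $\sum_a\|\partial_a\psi_T\|^2\le T^2$, its
modulus is at most
\[
T^2\sqrt{2\pi p/n}=\gamma^{-1/2}\tau^2\sqrt{2\pi/(\kappa p)} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{algorithm}]
The vector $\Psi$ of Lemma \ref{rotation} is the state \eqref{state}, regarded as a
function of $g$. Hence
\[
\E e_\tau(g)=\ip\Psi{H\Psi}=2\operatorname{Re}\ip\Psi{A\Psi}.
\]
By Lemmas \ref{eigenvector} and \ref{rotation}, $\ip\Psi{A\Psi}$ differs from
$\ii(-\ii y_T)=\gamma^{-1/2}\tanh\tau$ by at most $C\gamma^{-1/2}\tau^4e^{2\tau}\sqrt\eta$. This is
the first assertion.

Now let $\tau=\frac18\log\frac1\eta$, which is at least $1$. Then $1-\tanh\tau\le2\eta^{1/4}$ and
$\tau^4e^{2\tau}\sqrt\eta=\tau^4\eta^{1/4}\le C\eta^{1/5}$. Therefore
\begin{equation}\label{lower}
\E\lambda(g)\ge\E e_\tau(g)\ge\frac2{\sqrt\gamma}\big(1-C\eta^{1/5}\big).
\end{equation}
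Together with the upper bound of Section \ref{Upper}, this gives the second assertion.
Since $\lambda-e_\tau\ge0$, Markov's inequality shows that $\sqrt\gamma\,(\lambda-e_\tau)\to0$ in
probability as $\eta\to0$. The last assertion follows because $\sqrt\gamma\,\lambda\to2$ in
probability, as we verify next.
\end{proof}

\section{Universality and Fluctuations}\label{Univ}

\begin{proof}[Completion of the proof of Theorem \ref{energy}]
The lower bound is \eqref{lower}. For any couplings $\xi,\xi'$,
\[
|\lambda(\xi)-\lambda(\xi')|\le M^{-1/2}\sum_a|\xi_a-\xi_a'|\le\Big(\sum_a|\xi_a-\xi_a'|^2\Big)^{1/2}.
\]
The tail bound is thus the Gaussian concentration inequality for Lipschitz functions.
It implies that $\sqrt\gamma\,(\lambda-\E\lambda)\to0$ in probability as $\eta\to0$, and so
$\sqrt\gamma\,\lambda\to2$. For spins, $2/\sqrt\gamma=\sqrt{3n}/p$.
\end{proof}

For general couplings we use two known inequalities. The first is Crawford's
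comparison of pressures \cite[Section 3]{Cr}. If the $X_a$ are self-adjoint matrices,
and the $\xi_a$ are i.i.d.\ with mean $0$ and variance $1$, then for $\beta>0$,
\begin{equation}\label{crawford}
\Big|\E\log\Tr e^{\beta\sum_a\xi_aX_a}-\E\log\Tr e^{\beta\sum_ag_aX_a}\Big|
\le9\beta^3\,\E|\xi_a|^3\sum_a\|X_a\|_{\mathrm{op}}^3 .
\end{equation}
The second is the matrix Khintchine inequality \cite[Theorem 4.1.1]{Tropp}. For
self-adjoint $D\times D$ matrices $X_a$ and independent uniform signs $\varepsilon_a$,
\begin{equation}\label{khintchine}
\E\Big\|\sum_a\varepsilon_aX_a\Big\|_{\mathrm{op}}
\le\sqrt{2\log(2D)}\,\Big\|\sum_aX_a^2\Big\|_{\mathrm{op}}^{1/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{universal}]
We have $\lambda\le\beta^{-1}\log\Tr e^{\beta H}\le\lambda+n/\beta$. So \eqref{crawford} with
$X_a=M^{-1/2}P_a$ gives
\[
|\E\lambda(\xi)-\E\lambda(g)|\le\frac n\beta+\frac{9\beta^2}{\sqrt m}.
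\]
The choice $\beta=n^{1/3}m^{1/6}$ proves the first inequality.

For the second we use Lindeberg's method and replace the couplings one at a time. At
the step which concerns $a$, the Hamiltonian is $H'+xM^{-1/2}P_a$, where $x$ is either
$\xi_a$ or $g_a$ and $H'$ is independent of both. The couplings in $H'$ are independent,
centered, and of variance $1$. By symmetrization, \eqref{khintchine} and Jensen's
inequality, $\E\|H'\|_{\mathrm{op}}\le C\sqrt n$.

Write $\Psi(x)$ for the state \eqref{state} as a function of $x$. By \eqref{derivative}, its
$j$th derivative has norm at most $(TM^{-1/2})^j$ in $\mathbb M_D$. The energy is
$F_1(x)+xM^{-1/2}F_2(x)$, where
\[
F_1(x)=\tr\big(\Psi(x)^*H'\Psi(x)\big),\qquad F_2(x)=\tr\big(\Psi(x)^*P_a\Psi(x)\big).
\]
The Leibniz rule gives $|F_1'''|\le8T^3M^{-3/2}\|H'\|_{\mathrm{op}}$ and
$|F_2''|\le4T^2M^{-1}$. We expand $F_1$ to second order and $F_2$ to first order at $x=0$.
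This shows that the energy differs from a quadratic polynomial in $x$, with
coefficients depending only on $H'$, by at most
\[
2\big(T^3\|H'\|_{\mathrm{op}}+T^2\big)M^{-3/2}|x|^3 .
\]
The polynomial has the same expectation for $x=\xi_a$ and for $x=g_a$. Also
$\E|g_a|^3\le2\le2\E|\xi_a|^3$ and $T\ge1$. Summing over the $M$ steps,
\[
|\E e_\tau(\xi)-\E e_\tau(g)|\le CT^3\sqrt n\,M^{-1/2}\,\E|\xi_a|^3=CT^3\sqrt{n/m}.
\]

Suppose finally that $m\ge n^4$. After multiplication by $\sqrt\gamma$, the two errors are at
most $C\sqrt\gamma\le C\sqrt\eta$ and $C\tau^3/(p^2\sqrt n)\le C\tau^3\eta$. For
$\tau=\frac18\log\frac1\eta$ both are $O(\eta^{1/5})$, and Theorems \ref{energy} and
\ref{algorithm} give the last assertion.
\end{proof}

\end{document}
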